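\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\folio}{\mathsf{folio}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\eps}{\varepsilon}

\title{\bf Disjoint Paths and Hitting Topological Minors\\ in General Graphs without a Double Exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The \textsc{Disjoint Paths} problem asks whether $k$ given pairs of vertices of an $n$-vertex graph can be joined by vertex-disjoint paths. On general graphs, the known running times are either doubly exponential in a power of $k$ or exponential in a power of $n$. We give a deterministic algorithm that runs in $2^{k^{O(\log k)}\log^{O(1)}n}$ time. The same bound holds for detecting a minor or a topological minor of size $k$, and it extends to hitting topological minors. The main ingredient is a rerouting theorem for paths that alternate between two vortices, with a bound that is quasi-polynomial in the width of the vortices.
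\end{abstract}

\section{Introduction}

\subsection{Topological minors and the size of the pattern}

For a finite family $\mathcal F$ of graphs, \textsc{$\mathcal F$-TM-Deletion} asks whether at most $k$ vertices can be removed from an $n$-vertex graph so that no member of $\mathcal F$ remains as a topological minor. Let $h$ be the largest number of vertices or edges in a member of $\mathcal F$. Even when nothing is deleted, one has to find disjoint paths between branch vertices. The dependence on $h$ is therefore governed by \textsc{Disjoint Paths}: given $k$ pairs of distinct terminals, decide whether they can be joined by vertex-disjoint paths. How fast the complexity of this problem grows with $k$ is a central question in making Graph Minors efficient~\cite{LSZ}. Its status is as follows.
\medskip

\noindent(1) \emph{Hitting topological minors.} Golovach, Stamoulis, and Thilikos~\cite{GST} proved that \textsc{$\mathcal F$-TM-Deletion} is fixed parameter tractable on planar graphs. They estimate the dependence on $h$ as a tower of five exponentials. Fomin et al.~\cite{FLPSZ} extended tractability to all graphs. The case with no deletions is due to Grohe et al.~\cite{GKMW}.
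\medskip

\noindent(2) \emph{Irrelevant vertices.} Robertson and Seymour~\cite{RS13} solve \textsc{Disjoint Paths} by deleting vertices until the treewidth is bounded. Cavallaro et al.~\cite{CGKTW} recently brought the running time of this method down to $2^{2^{k^{O(1)}}}n^2$. The method cannot avoid the double exponential, since there are instances of treewidth $2^{\Omega(k)}$ in which every vertex is needed~\cite{AK}.
\medskip

\noindent(3) \emph{Homology.} On planar graphs, Schrijver~\cite{Sch} gave an $n^{O(k)}$-time algorithm, and Lokshtanov et al.~\cite{LMPSZ} obtained $2^{O(k^2)}n^{O(1)}$ time. Cho, Oh, and Wiederrecht~\cite{COW} achieve $2^{O(k^2+g^2)}n$ time for Euler genus $g$. These results require an embedding in a surface.
\medskip

\noindent(4) \emph{Separators.} Once large clique minors have been eliminated, the treewidth is $O(k^{3/2}\sqrt n)$ by~\cite{AST}. This gives $2^{O(k^{3/2}\sqrt n\log n)}$ time on all graphs.
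\medskip

These bounds leave open that \textsc{Disjoint Paths} is NP-hard already for $\log^{O(1)}n$ pairs, which would explain the double exponential.

\subsection{Our contribution}

We show that this is not the case, unless all of NP can be solved in $2^{n^{o(1)}}$ time.

\begin{theorem}\label{main}
There is a deterministic algorithm that solves \textsc{Disjoint Paths} with $k\ge2$ pairs on $n$-vertex graphs in $2^{k^{O(\log k)}\log^{O(1)}n}$ time.
\end{theorem}

The running time is $2^{n^{o(1)}}$ whenever $k=2^{o(\sqrt{\log n})}$. The bound in (2) gives this only up to a small power of $\log n$. On graphs with $2^{k^{O(1)}}$ vertices, Theorem~\ref{main} replaces the double exponential by $2^{k^{O(\log k)}}$. We stress that our algorithm is not an FPT algorithm. Whether $2^{k^{O(1)}}n^{O(1)}$ time is possible remains open (see Section~\ref{discussion}).

\begin{corollary}\label{cor}
Let every graph in $\mathcal F$ have at most $h\geq 2$ vertices and edges. On general graphs, \textsc{$\mathcal F$-TM-Deletion} can be solved in $n^{k}\cdot 2^{h^{O(\log h)}\log^{O(1)}n}$ time. The same holds for hitting minors and, with $k=0$, for detecting minors and topological minors.
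\end{corollary}

\begin{proof}
Try all deletion sets and all of the $2^{O(h^2)}$ members of $\mathcal F$. Guess the branch vertices and their neighbors in the model. This leaves $n^{O(h)}$ instances of \textsc{Disjoint Paths} with at most $h$ pairs. For minors, note that $H$ is a minor of $G$ if and only if $G$ has a topological minor with $O(h)$ vertices and edges that contains $H$ as a minor.
\end{proof}

\subsection{High level description of the algorithm}

The polynomial structure theorem of Gorsky, Seweryn, and Wiederrecht~\cite{GSW} reduces the problem to a graph drawn in a surface with vortices, where all parameters are at most $d=k^{O(1)}$. The vortices cut a solution into \emph{segments} that lie in the surface.

\paragraph{Rerouting in strips.}
Suppose that many parallel segments run between two vortices and are crossed by a large grid. Rerouting such a configuration goes back to the unique linkage theorem~\cite{RS21}. Waiting for the state of the vortices to repeat takes exponentially many segments. We show that $d^{O(\log d)}$ suffice (Theorem~\ref{strip}). The crossings in the two vortices together give a switch that permutes all paths that visit the surface frequently. The other paths are disturbed by the switch, and we repair them with further switches.

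\paragraph{Shallow solutions.}
It follows that some solution has only $d^{O(\log d)}$ \emph{deep} segments. All others stay within distance $d^{O(\log d)}\log n$ of the vortices (Lemma~\ref{shallow}). This normal form takes the place of the model combing theorem of~\cite{GST}.

\paragraph{Deep segments and conflicts.}
The deep segments may wind exponentially often, so we do not construct them by dynamic programming. Following Schrijver~\cite{Sch}, we guess their homology class. Their existence then becomes a 2-CNF formula, which restricts the shallow part of the solution only through pairwise conflicts.

\paragraph{Separating the conflicts.}
Each conflict is witnessed by a curve that the deep segments almost saturate. There are few ways in which they can cross such a curve. We find balanced separators made of few such curves, branch on the crossings, and recurse. The separators extend those formed by root paths~\cite{LT,Epp}. Branching on separators that are large but dominated by few objects is familiar from algorithms for \textsc{Independent Set}, see e.g.~\cite{GL}.

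\subsection{Organization of the paper}

Section~\ref{prelim} contains definitions and the results that we cite. Section~\ref{rerouting} proves the rerouting theorem and the existence of shallow solutions. Section~\ref{subroutines} presents the two subroutines, and Section~\ref{final} proves Theorem~\ref{main}. Section~\ref{discussion} discusses the running time and open problems.

\section{Definitions and preliminaries}\label{prelim}

\subsection{Basic concepts}

Graphs are finite and undirected, and may have parallel edges. Matchings need not be perfect. In a tree decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a bag is obtained by turning its adhesion sets into cliques.

\paragraph{Folios.}
A \emph{pattern} on a set $X$ is a graph on $X$ whose components are paths. A \emph{realization} of it in $G$ replaces its edges by paths of $G$ that are internally disjoint from each other and from $X$. We write $\folio(G,X)$ for the set of patterns that have a realization.

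If two edge-disjoint graphs share only vertices of $X$, the folio of their union consists of the patterns that are edge-disjoint unions of a pattern from each. For $X'\subseteq X$, the set $\folio(G,X')$ consists of the patterns realized in some member of $\folio(G,X)$. We call these operations \emph{gluing} and \emph{restricting}. Both take $2^{O(|X|^2)}$ time.

\paragraph{Surfaces and bands.}
A surface $\Sigma$ is compact and connected and has non-empty boundary. The components of $\partial\Sigma$ are its \emph{cuffs}. We put $\beta(\Sigma)=1-\chi(\Sigma)=\dim H_1(\Sigma;\mathbb Z_2)$. There are at most $\beta(\Sigma)+1$ cuffs.

Consider a family of disjoint arcs that meet $\partial\Sigma$ exactly in their ends. An arc is \emph{trivial} if it bounds a disk together with an interval of $\partial\Sigma$. A \emph{band} is a disk bounded by two arcs of the family and two intervals of $\partial \Sigma$, called its \emph{sides}. The arcs in a band that join its two sides are its \emph{columns}, and the other arcs in it are its \emph{bumps}. We use two standard facts, valid for $\beta(\Sigma)\ge2$. First, the disks of trivial arcs are nested or disjoint. Second, the non-trivial arcs fall into at most $3\beta(\Sigma)$ \emph{classes}, each being a single arc or the set of columns of a band, and these bands are disjoint.

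We also use the planar form of Menger's theorem and the following result.

\begin{proposition}[\cite{RS6}]\label{disk}
Let a graph be drawn in a closed disk $\Delta$, and consider a non-crossing matching on vertices in $\partial\Delta$. Its pairs can be joined by disjoint paths provided that the following holds for every arc $\eta$ in $\Delta$ that has its ends in $\partial\Delta$ and meets the graph only in vertices: the number of vertices on $\eta$ is at least the number of pairs not contained in one component of $\Delta\setminus\eta$.
\end{proposition}

\subsection{Vortices}

A \emph{$d$-presentation} of a graph $\hat G$ consists of
\begin{itemize}
\item a graph $G_0$ drawn in a surface $\Sigma$ with $2\le\beta(\Sigma)\le d$, which meets $\partial\Sigma$ exactly in \emph{boundary vertices} $v_1,\dots,v_p$ of degree at most one, listed cuff by cuff in cyclic order, with at least one on each cuff, and
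\item a graph $Y$ with a path decomposition $(B_1,\dots,B_p)$, where $|B_i|\le d$,
\end{itemize}
such that $\hat G$ arises from the disjoint union of $G_0$ and $Y$ by identifying each $v_i$ of degree one with some $y_i\in B_i$ and dropping the other $v_i$. The vertices of $Y$ are \emph{outer}, and the other vertices of $\hat G$ are \emph{inner}. An edge is \emph{inner} if it has an inner end, and \emph{outer} otherwise. The \emph{faces} are the components of $\Sigma\setminus G_0$.

The usual embedding with vortices becomes a presentation if we give every surface edge at a vortex its own end on the cuff and repeat bags accordingly. In these terms, the structure theorem reads as follows.

\begin{proposition}[\cite{GSW}]\label{structure}
There is an algorithm that, given $G$ and $t$, outputs in $2^{t^{O(1)}}n^{O(1)}$ time either a $K_t$-minor model or a tree decomposition of $G$ with the following data, for some $q=t^{O(1)}$. Each torso comes with an \emph{apex set} of at most $q$ vertices and a $q$-presentation of the torso minus this set, in which the bags $B_i$ of different cuffs are disjoint.
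\end{proposition}

Adhesion sets are cliques in such torsos, so they also have size $t^{O(1)}$.

\begin{proposition}[{\cite[Section 6]{RS13}}]\label{clique}
There are a constant $c_0$ and a polynomial-time algorithm that, given an instance of \textsc{Disjoint Paths} with $k$ pairs and a $K_{c_0k}$-minor model, finds a non-terminal vertex whose deletion does not change the answer.
\end{proposition}

\paragraph{Vortex instances.}
A \emph{$d$-vortex instance} $(G,X)$ comes with a $d$-presentation of a graph $\hat G$ such that $X\subseteq B_i$ for all $i$. The graph $G$ is the edge-disjoint union of the inner edges of $\hat G$ and of graphs called \emph{parts}. Each part meets $\hat G$ and the other parts only in its \emph{attachments}, which form a clique of outer vertices of $\hat G$. The folio of each part on its attachments is given.

\section{Rerouting linkages inside strips}\label{rerouting}

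A \emph{strip} of length $N$ consists of the rectangle $[0,N+1]\times[0,1]$, the \emph{columns} $\{i\}\times[0,1]$ for $i=1,\dots,N$, and a set of ears. The ends of the columns are the \emph{points}. An \emph{ear} is a pair of points on the same \emph{side}, top or bottom. It stands for a connection outside the rectangle, so ears may cross. Distinct ears are disjoint, and a point in no ear is \emph{loose}. We require that columns and ears form disjoint paths and no cycles. These are the \emph{paths of the strip}, and their ends are the loose points.

An \emph{interval} is a set of consecutive columns, and a \emph{gap} is the space between two consecutive columns. An ear \emph{covers} a gap or an interval if it has one end to its left and one to its right. A \emph{$d$-strip} has at most $d$ loose points, and each of its gaps is covered by at most $d$ ears of each side.

A \emph{drawing} consists of disjoint arcs in the rectangle and a set of ears. It \emph{realizes} a matching if each pair is joined by its own path of arcs and ears. A strip is \emph{reducible} if the pairs of ends of its paths are realized by a drawing that omits at least one ear.

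\begin{theorem}[Strip Rerouting]\label{strip}
There is a function $N(d)=d^{O(\log d)}$ such that, for $d\ge2$, every $d$-strip of length at least $N(d)$ is reducible.
\end{theorem}

The proof occupies the next three subsections. If an ear joins consecutive points, we omit it and join the other ends of its two columns directly. So we assume that there is no such ear.

\subsection{Blocks and switches}

\paragraph{Choosing the scale.}
Let $\eps=1/200$ and $Q=12d^3$, and let $P\ge10d$ be a polynomial in $d$ to be fixed in Subsection~\ref{zones}. For an interval $I$ and a side $s$, let $M_s(I)$ be the largest number of ears on side $s$ that have both ends in $I$ and cover a common gap.

Start with an interval whose length is a power of $P$. While the current interval $I$ has a subinterval $J$ of length $|I|/P$ with $M_s(J)<(1-\eps)M_s(I)$ for some $s$, replace $I$ by $J$. Neither value $M_s$ ever increases, so this stops after $O(\log d)$ steps. For a suitable $N(d)=P^{O(\log d)}$ we end with $|I|=P\ell$, where $\ell\ge10d$.

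Keep only the columns of $I$ and the ears with both ends in $I$. It suffices to reduce this strip. It has at most $5d$ loose points and hence at most $3d$ paths. Write $M_s=M_s(I)$, and assume by symmetry that $M:=M_{\rm top}\ge M_{\rm bottom}$. All constructions below take place in a subinterval $I'$ of length $\Omega(P\ell/d)$ that has no loose point and avoids the first and last $\ell$ columns of $I$.

Every interval of length $\ell$ has a gap covered by at least $(1-\eps)M_s$ ears of side $s$ lying inside it. Hence it is covered by at most $\eps M_s$ ears of side $s$. Applying this on both sides of a gap gives:
\begin{quote}
$(*)$ At most $2\eps M_s$ ears of side $s$ cover a given gap and have an end more than $\ell$ columns away from it.
\end{quote}

\paragraph{Blocks.}
Let $g=30d\ell$. An ear is \emph{long} if its ends are more than $g$ apart, and \emph{short} otherwise. By $(*)$, a gap is covered by at most $2\eps M_s$ long ears of side $s$. An interval of length $g$ contains at most $4d$ ends of long ears. It therefore contains an interval of length $5\ell$ with no such end, which we call a \emph{block}.

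On either side, the number of short ears covering a gap changes by exactly one at each column of a block. A local maximum of this number is a \emph{peak}, and its value is the \emph{height}. From any gap in the central part of the block we can climb to a peak in at most $d$ steps. Starting in the middle fifth of the block, fix a top peak of height $a\ge(1-\eps)M$. The gap immediately to its left is the \emph{marker} of the block. Fix a bottom peak whose height $b$ is at least $(1-\eps)M_{\rm bottom}$ and at least the number of short bottom ears covering the marker.

From now on, the peaks of a block are these two. Both peaks and the marker are more than $\ell$ columns away from the ends of the block. The marker is covered by at least $a-1$ and at most $a+b-1$ short ears. The \emph{type} of the block consists of $a$, $b$, and the number of long ears of each side that cover it.

\begin{lemma}[Switch]\label{switch}
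Consider $Q$ blocks at pairwise distance at least $3g$. Let $R$ be a subrectangle that extends from distance $g$ before the first block to distance $g$ after the last, with $c$ terminals on each of its two vertical edges. Suppose that either
\begin{enumerate}
\item[(i)] $R$ touches side $s$ and all peaks on side $s$ have height at least $c$, or
\item[(ii)] $R$ touches both sides, all top and bottom peaks have heights $a$ and $b$, and $c=a+b-1$.
\end{enumerate}
Then every matching on the terminals is realized by a drawing in $R$ whose ears are short and cover peaks on their own side.
\end{lemma}

\begin{proof}
Draw $c$ horizontal strands, numbered starting from side $s$. Consider a peak of height at least $p\ge2$. The ear that starts immediately before it differs from the ear that ends immediately after it. Choose $p$ short ears covering the peak, including these two. Send strands $1,\dots,p$ to their left ends, taken from left to right. Let their right ends, taken from right to left, continue as strands $1,\dots,p$. No arcs cross, the other strands are unaffected, and everything happens within distance $g$ of the peak.

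The strand that enters at position $p$ leaves at a smaller position. So $p-1$ peaks suffice to bring any of the first $p$ strands to position $1$. Likewise, the strand that leaves at position $p$ entered at a smaller one. Arguing backwards, $p-1$ further peaks suffice to bring a strand from position $1$ to position $p$. Doing this for $p=c,c-1,\dots,2$ realizes any permutation in case (i) with at most $d^2$ blocks.

In case (ii), every permutation is a product of at most $6d$ transpositions involving position $a$. Each of them acts within the top $a$ or within the bottom $b$ strands. So $6d^3$ blocks suffice.

Finally, extend the given matching to a perfect one. It is the composition of a permutation, a non-crossing matching, and another permutation.
\end{proof}

Put $g'=5g(d+1)(Q+2)$. A \emph{collar} is a thin rectangle along one side $s$, over an interval of length at least $g'$.

\begin{lemma}\label{collar}
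Every matching on at most $(1-\eps)M_s$ terminals on the boundary of a collar is realized by a drawing in the collar. Moreover, some ear with both ends in the collar is omitted and contains no terminal.
\end{lemma}

\begin{proof}
There are at most $d$ terminals, so some stretch of the collar of length $4g(Q+2)$ has none. It contains $Q+1$ blocks at pairwise distance at least $3g$ and at distance at least $g$ from its ends. On $Q$ of them, build a switch of kind (i) with $c=\lceil(1-\eps)M_s\rceil$. Lead the terminals to its left to its left edge and the others to its right edge, without crossings. The short ears at the peak of the remaining block are omitted.
\end{proof}

\subsection{Zones}\label{zones}

There are at most $(d+1)^4$ types, and $g'/\ell$ is polynomial in $d$. So we can fix $P$ such that $I'$ contains $(3d+2)(4d+2)(Q+1)$ blocks of one type at pairwise distance at least $g'$. Split them into \emph{groups} of $Q+1$ consecutive blocks. The \emph{span} of a group is the smallest interval containing it.

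Consider a run of $4d+2$ consecutive groups and a gap between its two middle groups. At most $2d$ ears cover this gap. So there are a group to its left and a group to its right whose spans contain no end of these ears. Call the interval between the two spans the \emph{middle cell}. By this choice:
\begin{quote}
$(**)$ Every ear that covers the middle cell covers both spans.
\end{quote}
The intervals between consecutive blocks of either group are also called \emph{cells}. The columns between the first marker of the left group and the last marker of the right group form a \emph{zone}. In this way we obtain $3d+2$ zones at pairwise distance at least $g'$.

A \emph{port} of a zone is a point in it whose ear has its other end outside. It is a left or a right port according to the position of that end. It is \emph{soft} if its ear is short, and \emph{hard} otherwise.

\begin{lemma}\label{zone}
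Every matching on the ports of a zone in which no two hard ports are paired is realized by a drawing inside the zone. This drawing omits an ear with both ends in the zone.
\end{lemma}

\begin{proof}
We first make a drawing whose arcs may cross, but only inside the collars over the cells.

Consider a cell within a group, and one side. The two adjacent blocks have the same type. So the number of long ears that cover the left block and end in the cell equals the number that start in the cell and cover the right block. Join their ends in the cell by any bijection, inside the collar. By $(**)$, this extends every hard port by a path, possibly trivial, to a point in the middle cell. These paths use distinct ears, all with both ends in the zone.

Build a switch of kind (ii) on the last $Q$ blocks of the left group. There are at most $a+b-1$ soft left ports, and we lead them to its left edge. If two of them are paired, the switch joins them. It sends the other matched ones to its right edge in the following order, from top to bottom: those paired with hard top ports, with soft right ports, and with hard bottom ports. Do the symmetric construction in the right group, with the same order on the pairs of a soft left and a soft right port. In the middle cell, join these pairs directly. Lead the remaining strands into the top or bottom collar, and there to the extensions of their hard partners.

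It remains to remove the crossings. Consider the collar over a cell on side $s$. Its terminals are the points in use and the places where an arc enters it. A short ear in use with an end in the cell covers a peak of an adjacent block, or its marker if that block is the first or last one. By $(*)$ there are at most $4\eps M_s$ such ends, and each gives two terminals. Long ears give at most $4\eps M_s$ terminals, since each covers an adjacent block. The strands led to hard partners give at most $4\eps M_s$ more. As $16\eps\le1-\eps$, Lemma~\ref{collar} redraws the collar without crossings and provides the omitted ear.
\end{proof}

\subsection{Proof of Theorem~\ref{strip}}

Let $\lambda=\lfloor4\eps M\rfloor$. A gap is covered by at most $\lambda$ long ears, so a zone has at most $2\lambda$ hard ports. Orient each path of the strip. A \emph{visit} to a zone is a maximal subpath inside it; its ends are ports. A \emph{return} is a subpath between two consecutive visits of a path to the same zone.

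\paragraph{A zone with many returns.}
Suppose that some zone has at least $\lambda$ returns with two soft ends. For each path visiting it, keep the portions before its first and after its last port in this zone, and pair these two ports. At most $\lambda$ of the pairs consist of two hard ports. For each of those, take a private return with soft ends, and pair the two ports with its two ends instead. Lemma~\ref{zone} shows that the strip is reducible.

So we may assume that $\lambda\ge1$ and that each zone has at most $3\lambda$ returns. Then $M\ge50$, and each zone has at least $(1-\eps)M-1\ge48\lambda$ soft right ports.

\paragraph{Wires.}
While some path visits exactly one of the remaining zones, discard that zone. Each path causes at most one such step. We are left with zones $Z_1,\dots,Z_r$, from left to right, where $r\ge2$. Every path visits none or at least two of them. From now on we consider only these zones.

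A \emph{wire} is a subpath between two consecutive visits of a path that lie in different zones, say $Z_i$ and $Z_j$ with $i<j$. Its \emph{range} is $\{i,\dots,j\}$. It is \emph{good} if $j=i+1$ and both its ends are soft, and \emph{bad} otherwise.

Consider a bad wire whose range contains $i$. If one of $i-1,i,i+1$ is interior to its range, the wire has a long ear covering that zone. Otherwise it has a hard port in one of these three zones. So there are at most $3\lambda+6\lambda$ such wires. Since ranges are intervals, we can color the bad wires with $9\lambda$ colors so that wires of one color have disjoint ranges.
\medskip

\noindent\emph{Claim:} At least $9\lambda$ paths have a soft port of $Z_1$ and a soft port of $Z_r$ as their first and last ports, in some order.
\smallskip

\noindent\emph{Proof of Claim:} Exclude the at most $6\lambda$ paths that visit $Z_1$ or $Z_r$ more than once. Also exclude the at most $4\lambda$ paths with a long ear covering one of the four markers that bound $Z_1$ and $Z_r$. The excluded paths make at most $13\lambda$ visits to $Z_1$. So at least $22\lambda$ soft right ports of $Z_1$ lie on other paths.

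Such a path has a column between $Z_1$ and $Z_r$, and both its ends lie outside $I'$. From that column, in either direction, it has to pass through $Z_1$ or $Z_r$ by a visit, because none of its ears covers them. So it passes through $Z_1$ in one direction and through $Z_r$ in the other, and never comes back. It has the required first and last ports, and only one right port in $Z_1$. The claim follows.

\paragraph{The new routes.}
Consider a path with first port in $Z_i$ and last port in $Z_j$. If $i\ne j$, its \emph{itinerary} is the monotone sequence $i,\dots,j$. If $i=j$, it is $i,i\pm1,i$, with the sign pointing to another zone that the path visits. For every $l$, the itinerary steps between $l$ and $l+1$ at most as often as the path has wires whose range contains both.

Assign to each color its own path from the Claim. This path takes all bad wires of that color in place of the corresponding steps. Every bad wire is now in use. Hence, for each $l$, there are enough good wires between $Z_l$ and $Z_{l+1}$ to give one to each remaining step.

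Keep all wires, the portions of the paths before their first and after their last ports, and the paths that visit no zone. In each zone, pair the ports that are consecutive on a new route. Every pair contains a soft port. For a path without a color, this holds because it takes at least one wire, and only good ones. For a path with a color, its first and last ports are soft and no two of its bad wires end in the same zone. Applying Lemma~\ref{zone} to all zones shows that the strip is reducible. \qed

\subsection{Shallow realizations}

Let $\hat G$ have a $d$-presentation with $|V(G_0)|\le n$, and let $X$ be contained in all bags. The \emph{distance} between two vertices of $G_0$ is the least number of steps from one to the other, where a step joins two vertices on a common face. The \emph{depth} of a vertex is its distance from the boundary vertices. Put
\[
N=N(10d)\qquad\text{and}\qquad D=2N(\log_2 n+2).
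\]
A \emph{segment} of a realization $L$ of a pattern on $X$ is a path of $G_0$ between two boundary vertices whose edges all belong to $L$. The segments are disjoint arcs, and they contain all edges of $L$ in $G_0$. A segment is \emph{deep} if it has a vertex of depth more than $D$.

\begin{lemma}\label{shallow}
If a pattern on $X$ has a realization $L$ in $\hat G$, then it has one with at most $3dN$ deep segments whose outer edges all belong to $L$.
\end{lemma}

\begin{proof}
Among the realizations whose outer edges belong to $L$, choose one with the fewest segments. Order each class of non-trivial segments along its band. The \emph{region} of a trivial segment is its disk. The region of a non-trivial segment that is not first in its class is the band between it and its predecessor.

While possible, replace a segment by another path with the same ends that lies in its region and avoids the other segments. This terminates, because each replacement shrinks the disk of the segment, or the band between it and the first segment of its class. Afterwards, no inner vertex $v$ of a segment can be bypassed within its region. By planarity:
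\begin{quote}
$(\dagger)$ Some face in that region is incident with $v$, and with a boundary vertex or a vertex of another segment.
\end{quote}

\noindent\emph{Claim:} Consider a band with $N$ columns and vertices $u_1,\dots,u_N$ on them, in order, such that consecutive ones share a face in the band. Then $u_1$ is within distance $2N$ of a boundary vertex or of a bump of the band.
\smallskip

\noindent\emph{Proof of Claim:} We first associate a strip with the band. From each end of a column, follow the realization away from that column until it meets $X$ or enters a column. If it enters a column on the same side without meeting $X$, the two ends form an ear.

Let $J$ be a side, or an initial piece of it that ends at a column. The indices of its boundary vertices form at most two intervals. Every segment other than a column has both ends or no end in $J$. So a followed subpath that leads from $J$ to a column end outside $J$ contains a vertex of one of the at most four bags at the ends of these intervals. There are thus at most $4d$ such subpaths. Hence a gap is covered by at most $4d$ ears of each side, and there are at most $8d+2|X|\le10d$ loose points. By Theorem~\ref{strip}, the strip is reducible. Discarding unused arcs from the drawing leaves a non-crossing matching with fewer than $N$ pairs.

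Suppose that the band contains $N$ disjoint paths, called rows, from its first to its last column that avoid the bumps. We apply Proposition~\ref{disk} to the union of rows and columns. An arc $\eta$ that meets both sides meets all rows. If $\eta$ misses one side, then every pair counted for $\eta$ has a member on the other side whose column meets $\eta$, and these columns are distinct. So the matching can be realized by disjoint paths. This gives a realization with fewer segments and no new outer edge, a contradiction.

By Menger's theorem, some curve between the two sides meets the graph in the band, with the vertices of bumps deleted, only in fewer than $N$ vertices. It crosses the curve through $u_1,\dots,u_N$. Follow the latter from $u_1$ to the crossing. Then follow the former until it reaches a face incident with a bump or a boundary vertex. The claim follows.
\medskip

We show by induction on $j$ that if a trivial segment has a vertex $u_1$ of depth more than $2Nj$, then its disk contains at least $2^j$ segments. This is clear for $j=0$. For $j\ge1$, repeated use of $(\dagger)$ gives vertices $u_1,\dots,u_N$ on nested segments, which are exactly the columns of a band. By the Claim, some bump of this band has a vertex of depth more than $2N(j-1)$. So does the segment through $u_N$. Their disks are disjoint, which completes the induction. Therefore trivial segments have depth at most $2N(\log_2n+1)$ throughout.

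Finally, let $u_1$ lie on a non-trivial segment with at least $N-1$ predecessors in its class. Repeated use of $(\dagger)$ either reaches a boundary vertex or a trivial segment within $N$ steps, or produces the situation of the Claim. In both cases $u_1$ has depth at most $D$. So each of the at most $3d$ classes contains fewer than $N$ deep segments.
\end{proof}

\section{The two main subroutines of the algorithm}\label{subroutines}

Fix a $d$-vortex instance of size $n$, and delete isolated inner vertices. A vertex is \emph{shallow} if it is outer or has depth at most $D$. We call a quantity \emph{small} if it is $(N\log n)^{O(1)}$, and \emph{moderate} if its logarithm is small.

\subsection{Encoding the deep segments}

This subsection adapts the homology method of Schrijver~\cite{Sch}, including his way of enumerating homology classes. We use involutions as generators so that $\Sigma$ need not be orientable.

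\paragraph{Schemes.}
Let $m\le3dN$ and $\Gamma=\langle g_1,\dots,g_m\mid g_j^2=1\rangle$. Its Cayley graph $T$, with edges $\{x,xg_j\}$, is a tree on which $\Gamma$ acts by left multiplication. A \emph{gain} $\varphi$ assigns an element of $\Gamma$ to each of the two ways of crossing an edge of $G_0$, the two being inverse to each other. For a map $f$ from faces to $\Gamma$, the gain $\varphi^f$ takes the value $f(F)^{-1}\varphi(e)f(F')$ on a crossing $e$ from $F$ to $F'$.

A gain is \emph{balanced} if its product around every inner vertex is $1$. In this case, fix an angle at each inner vertex $v$. Let $\gamma_i$ be the product of $\varphi$ from that angle to the $i$-th angle at $v$, let $F_i$ be the face of the $i$-th angle, and put
\[
f(v)=\{\gamma_if(F_i): i=1,\dots,\deg v\}.
\]

A \emph{scheme} consists of
\begin{itemize}
\item $m$ disjoint pairs of boundary vertices, each of these vertices being incident with an inner edge,
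\item a balanced gain $\varphi$ and a finite subtree $T_0$ of $T$, and
\item prescribed values $f(F)\in T_0$ on the faces meeting $\partial\Sigma$, such that $\varphi^f$ is $g_j$ on the two edges at the $j$-th pair and $1$ on all other edges at boundary vertices.
\end{itemize}
A map $f$ from faces to $T_0$ is \emph{valid} if it has the prescribed values and each $f(v)$ is a single vertex or an edge of $T$.

Let $f$ be valid. At each inner vertex, $\varphi^f$ equals one generator on an even number of edges and equals $1$ on the others. So the edges of value $g_j$ contain a path joining the $j$-th pair. These $m$ paths are disjoint, consist of inner edges, and avoid every $v$ with $|f(v)|=1$. The next lemma is a converse.

\begin{lemma}\label{schemes}
There is an algorithm with the following specifications:

\smallskip\noindent{\bf List\_Schemes}

\noindent{\sl Input:} a $d$-vortex instance.

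\noindent{\sl Output:} a list of schemes with the following property. Consider any $m\le3dN$ disjoint paths of $G_0$ between boundary vertices, each with an inner vertex. Then some listed scheme has their ends as its pairs and has a valid $f$ with $|f(v)|=1$ for all inner vertices $v$ outside the paths.

\smallskip\noindent The algorithm runs in moderate time.
\end{lemma}

\begin{proof}
Let $\psi$ be $g_j$ on the $j$-th path and $1$ elsewhere. We first list all possible products of $\psi$ along a path $\eta$ of the dual graph. View $\eta$ as an arc that crosses the given paths at most $n$ times. Cut $\Sigma$ along $\eta$, and mark the two ends of $\eta$ on the new cuff. The paths fall into disjoint arcs.

If one of these arcs cuts off a disk at the new cuff that has no marked point, push an innermost such arc across $\eta$. This cancels a factor $g_jg_j$. When no such arc remains, at most $2m$ arcs have an end on an old cuff. The others form $O(d)$ classes of non-trivial arcs and at most three nested families of trivial ones. After splitting the classes at the marked points, we have $O(d)$ bundles, each of which matches two runs of consecutive crossings monotonically. The positions and directions of the bundles, and the ends of the at most $2m$ other arcs, determine which path makes each crossing. So we can list $(n+d+m)^{O(d+m)}$ candidates for the product. Let $T_0$ be the subtree spanned by them and by $1$.

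Let $E_0$ be the set of edges at boundary vertices that are not on the paths. Extend a spanning forest of the duals of $E_0$ to a rooted spanning tree of the dual graph. Let $f(F)\in T_0$ be the product of $\psi$ from the root to $F$, and put $\varphi(e)=f(F)\psi(e)f(F')^{-1}$ for a crossing $e$ from $F$ to $F'$. Then $\varphi$ is balanced and $\varphi^f=\psi$. So $f$ is valid for the resulting scheme and has the required property.

It remains to guess this scheme. The gain $\varphi$ is $1$ on $E_0$ and on the edges dual to the tree. The other edges form a graph with connected complement in $\Sigma$, hence with cycle rank at most $d$, that contains at most $2m$ boundary vertices. Removing at most $d+2m$ of its edges leaves a forest with at most one boundary vertex per component. We guess the removed edges and their gains, each of which lies in $T_0\cdot\{1,g_1,\dots,g_m\}\cdot T_0^{-1}$. Balance then determines $\varphi$ on the forest, leaf by leaf. Finally, $f$ is constant along each cuff between consecutive ends of paths, so $O(d+m)$ further guesses give the pairs and the prescribed values. We output all guesses that form a scheme.
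\end{proof}

\paragraph{Marks and conflicts.}
Fix a scheme that has a valid map. A \emph{mark} is a pair $(v,a)$, where $v$ is a shallow inner vertex and some valid $f$ has $f(v)=\{a\}$. We say that this $f$ \emph{satisfies} the mark. Two marks \emph{conflict} if no valid map satisfies both.

The \emph{radial graph} has a node for each vertex and each face of $G_0$, and an edge for each angle. It is drawn in $\Sigma$ together with $G_0$. Going from an inner vertex through its $i$-th angle has gain $\gamma_i$, and going back has gain $\gamma_i^{-1}$. For a walk $W$ on faces and inner vertices, let $\varphi(W)$ be the product of its gains. Let $|W|$ be the number of vertex occurrences on $W$ other than its two ends. For a valid $f$, translate the value of each node of $W$ by the gain of the walk up to that node. The translated values of consecutive faces are then equal or adjacent in $T$.

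\begin{lemma}\label{conflicts}
Every set of pairwise non-conflicting marks is satisfied by one valid map. If $(v,a)$ and $(v',a')$ conflict, there is a walk $W$ from $v$ to $v'$ with
\[
\dist_T(a,\varphi(W)a')>|W|.
\]
In moderate time, one can test whether a valid map exists and compute all marks, all conflicts, and one such walk for each conflict, called its \emph{witness}.
\end{lemma}

\begin{proof}
A \emph{half-tree} is a component of $T$ minus an edge. For each face $F$ and each edge of $T_0$, take a Boolean variable that says which of the two half-trees contains $f(F)$. For the other half-trees $U$, the statement $f(F)\in U$ is a constant. The prescribed values give unit clauses.

We impose constraints $\dist_T(\gamma f(F),\gamma'f(F'))\le c$. There is one with $c=1$ for every two angles at an inner vertex, and one with $c=0$, $F=F'$, and $\gamma=\gamma'=1$ for every face. Suppose that $x,x'\in T_0$ violate a constraint. The first and last edges of the path from $\gamma x$ to $\gamma'x'$ cut off half-trees $\gamma U\ni\gamma x$ and $\gamma'U'\ni\gamma'x'$ at distance more than $c$. We add the clause ``$f(F)\notin U$ or $f(F')\notin U'$''. The clauses with $c=0$ make the half-trees chosen for a face intersect pairwise, so they determine a vertex of $T_0$. Hence the satisfying assignments of this 2-CNF formula are exactly the valid maps.

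A mark is a conjunction of literals. In a satisfiable 2-CNF formula, a set of literals can be satisfied unless there is a chain of implications from one of them to the negation of one of them. This proves the first assertion.

For conflicting marks, take a shortest such chain. It uses no unit clause, since each mark is satisfiable on its own. Each implication leads from $f(F)\in U$ to $f(F')\in T\setminus U'$, and $\gamma'(T\setminus U')$ contains all vertices within distance $c$ of $\gamma U$. The implications with $c=1$ trace a walk $W$ from $v$ to $v'$. After translation, the last half-tree contains the ball of radius $|W|$ around $a$, but it does not contain $\varphi(W)a'$.
\end{proof}

\subsection{Separating the conflicts}

Take a breadth-first forest of the radial graph, rooted at the boundary vertices. Keep only the roots and the paths to shallow inner vertices, and call the result \emph{the forest}. A \emph{root path} joins one of its nodes to its root. It has at most $D$ inner vertices, and its first face has a prescribed value. Consequently, if $(v,a)$ is a mark and $f$ is valid, then $f(v)$ lies within distance $2D$ of $a$.

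A \emph{guard} is a root path or a witness. The following lemma is the reason why a long witness is as cheap as a root path.

\begin{lemma}\label{guards}
Given $O(d)$ guards, one can list sets of marks in moderate time so that
\begin{enumerate}
\item[(i)] for every valid $f$, some listed set contains all marks satisfied by $f$, and
\item[(ii)] no listed set contains two conflicting marks whose witness meets a guard.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{trace} of a valid $f$ is its restriction to the faces and inner vertices on the guards. A root path admits $(m+2)^{O(D)}$ traces. On a witness $W$, the translated values of the faces form a sequence of $|W|$ steps in $T$, each of length at most one. Its ends are at distance more than $|W|-4D$. So all but at most $4D$ steps move towards the last value, and such a step also determines the value of the vertex it passes. The trace on $W$ is thus determined by the values at its ends and by the positions and outcomes of the exceptional steps. We can therefore list a moderate number of candidates $\rho$ that include all traces. Each candidate assigns to a face a single vertex of $T$, and to an inner vertex a single vertex or an edge.

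For each $\rho$, list the set of marks $(v,a)$ with the following two properties. First, some valid $f$ satisfies $(v,a)$ and has $f(x)\subseteq\rho(x)$ wherever $\rho$ is defined. This is a 2-SAT test. Second, $\rho(v)=\{a\}$ if $v$ lies on a guard. Then (i) holds.

Suppose that two marks in this set conflict, and that their witness $W$ meets a guard in a node $x$. If $x$ is an end of $W$, then the valid map for the other mark satisfies both marks, which is impossible. Otherwise $x$ splits $W$ into $W_1$ and $W_2$. The two valid maps show that the set $\varphi(W_1)\rho(x)$ is within distance $|W_1|$ of $a$ and within distance $|W_2|$ of $\varphi(W)a'$. If $x$ is a face, this set is a single vertex and $|W|=|W_1|+|W_2|$. If $x$ is a vertex, the set has diameter at most one and $|W|=|W_1|+|W_2|+1$. Both cases contradict Lemma~\ref{conflicts}.
\end{proof}

Let $G_{\rm sh}$ be the subgraph of $\hat G$ induced by the shallow vertices.

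\begin{lemma}\label{separator}
There is an algorithm with the following specifications:

\smallskip\noindent{\bf Find\_Separation}

\noindent{\sl Input:} a scheme with a valid map, and a set $A$ of at least eight shallow vertices.

\noindent{\sl Output:} a separation $(V_1,V_2)$ of $G_{\rm sh}$ of order $O(d(d+D))$, and $O(d)$ guards, such that
\begin{itemize}
\item each of $V_1\setminus V_2$ and $V_2\setminus V_1$ contains at most $\frac78|A|$ vertices of $A$, and
\item if a mark at a vertex of $V_1$ conflicts with a mark at a vertex of $V_2$, their witness meets a guard.
\end{itemize}
The algorithm runs in moderate time.
\end{lemma}

\begin{proof}
In each witness, choose a path between its ends. Cut this path at the nodes of the forest, and discard the pieces that are edges of the forest. The remaining pieces, together with the edges of $G_0$ between nodes of the forest, are the \emph{links}.

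Remove a thin neighborhood of the forest from $\Sigma$. This leaves a surface $\Sigma'$ homeomorphic to $\Sigma$, in which each link is an arc with ends on the boundary. Assign each point of $\partial\Sigma'$ that runs along the forest to a nearby node, its \emph{owner}. We do this so that the descendants of any node own an interval, and the ends of a link are owned by its end nodes. Represent each inner vertex of $A$ by a point that it owns. Represent each outer vertex of $A$ by a point owned by some $v_i$ whose bag contains it. These representatives are distinct and are not ends of links.

Greedily choose a maximal set $\mathcal G$ of links that are disjoint in $\Sigma'$ and together do not separate it. Then $|\mathcal G|\le d$. Cut along $\mathcal G$, and traverse the resulting cuffs one after another. This gives a linear order on $\partial\Sigma'$ that consists of $O(d)$ boundary intervals. Call a link \emph{free} if it is disjoint from $\mathcal G$. A free link separates the cut surface, so its ends lie on one cuff. Hence two free links intersect whenever their ends alternate in the order.
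\medskip

\noindent\emph{Claim:} There are an interval $J$ of the order and at most two free links such that $J$ contains between $\frac18|A|$ and $\frac78|A|$ representatives, and every free link with exactly one end in $J$ intersects one of these links.
\smallskip

\noindent\emph{Proof of Claim:} Call a free link \emph{light} if fewer than $\frac18|A|$ representatives lie between its ends, and \emph{heavy} if more than $\frac78|A|$ do. If some free link is neither, take this link and the open interval between its ends.

Otherwise, choose a position $x$ with $\lceil|A|/8\rceil$ representatives before it and a position $y$ with that many after it, neither being the end of a link. Among the light links with ends on both sides of $x$, take one with the largest right end $x'$. If there is none, put $x'=x$. Define $y'$ symmetrically, and let $J=(x',y')$. This interval contains between $\frac12|A|-2$ and $\frac34|A|$ representatives. No heavy link has an end in $J$. If a light link leaves $J$ to the left, then its left end lies in $(x,x']$ by the choice of $x'$, so it intersects the link that ends at $x'$. The right side is symmetric. The claim follows.
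\medskip

The \emph{chosen} links are those of $\mathcal G$ and those of the Claim. The set $J$ consists of $O(d)$ intervals of $\partial\Sigma'$. As guards, take the root paths to the owners of the ends of these intervals, the root paths to the ends of the chosen links, and the witnesses from which chosen links were cut.

For a node outside these root paths, the interval owned by its descendants lies inside or outside $J$. Color the node $1$ or $2$ accordingly, and color the other nodes of the forest arbitrarily. An edge of the forest that avoids the root paths is monochromatic. So is a link that avoids them and intersects no chosen link.

Let $S$ consist of the inner vertices on the root paths, the bags of their roots, and all bags $B_i$ such that $v_i$ and $v_{i+1}$ differ in color. There are $O(d)$ bags of these kinds, so $|S|=O(d(d+D))$. For an outer vertex outside $S$, all $v_i$ whose bags contain it have the same color, and we give it that color. Let $V_j$ consist of $S$ and the shallow vertices of color $j$. The balance condition follows from the Claim.

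Consider an edge of $G_{\rm sh}$ with both ends outside $S$. If it belongs to $Y$, it lies in a bag and is monochromatic. If it belongs to $G_0$, it is a link that avoids the root paths. It is then not chosen, and it intersects no other link, so it is monochromatic too. Thus $(V_1,V_2)$ is a separation. Finally, a witness that meets no guard has both ends outside $S$ and joins vertices of the same color.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{final}

\subsection{Solving vortex instances}

\begin{lemma}\label{core}
Given a $d$-vortex instance $(G,X)$ of size $n$, one can compute $\folio(G,X)$ in $2^{d^{O(\log d)}\log^{O(1)}n}$ time.
\end{lemma}

\begin{proof}
An \emph{item} is a part or an inner edge with shallow ends. The \emph{attachments} of an edge are its ends, so the attachments of every item form a clique of $G_{\rm sh}$. Fix a scheme with a valid map. A \emph{marked realization} is a realization in a union of items, together with a mark at each inner vertex incident with one of its edges, such that no two of these marks conflict.

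We define a procedure $\mathbf{Solve}(\mathcal I,S,\Lambda)$. It receives a set $\mathcal I$ of items, a set $S$ of shallow vertices, and a set $\Lambda$ of marks. It returns the patterns on $S$ that have a marked realization in $\mathcal I$ with all marks in $\Lambda$. Let $A$ be the set of attachments of $\mathcal I$ outside $S$.

If $|A|<8$, we try all non-conflicting subsets of $\Lambda$ at vertices of $A\cup S$. Such a subset has at most one mark per vertex. For each of them, we discard the edges at unmarked inner vertices, glue the folios of the remaining items one at a time, and restrict to $S$.

Otherwise, we apply Lemma~\ref{separator} to $A$. We split $\mathcal I$ into $\mathcal I_1$ and $\mathcal I_2$ so that the attachments of $\mathcal I_j$ lie in $V_j$, and put $S'=S\cup(V_1\cap V_2)$. For every set $\Lambda'$ listed by Lemma~\ref{guards}, we call $\mathbf{Solve}(\mathcal I_j,S',\Lambda\cap\Lambda')$ for $j=1,2$, glue the answers, and restrict to $S$. We return the union of the results.

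This is correct. The marks of a marked realization are satisfied by one valid map (Lemma~\ref{conflicts}), so they all lie in some $\Lambda'$. Conversely, a mark in $\Lambda'$ used for $\mathcal I_1$ cannot conflict with one used for $\mathcal I_2$, because their witness would meet a guard. The recursion has depth $O(\log n)$, since $|A|$ drops by a factor of $\frac78$. Hence $S$ stays small if it starts small. Each call makes a moderate number of calls, so the total time is moderate.

Now go through the schemes of Lemma~\ref{schemes} that have a valid map. Let $X'$ consist of $X$ and the outer vertices $y_i$ for the vertices $v_i$ in the pairs of the scheme. Call $\mathbf{Solve}$ with all items, the set $X'$, and all marks. To each returned pattern add the edge $y_iy_j$ for every pair $\{v_i,v_j\}$, and output the patterns on $X$ that are realized in the resulting graph.

Every output pattern belongs to $\folio(G,X)$. Indeed, a valid map that satisfies the marks provides disjoint paths for the pairs, and they avoid all marked vertices.

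Conversely, take a realization in $G$. Replace each of its subpaths through a part, between consecutive attachments, by an edge of $\hat G$. Apply Lemma~\ref{shallow}, and expand the surviving outer edges again. We obtain a realization in $G$ that consists of at most $3dN$ deep segments and a remainder that lies in the items. By Lemma~\ref{schemes}, the remainder is a marked realization for a listed scheme whose pairs are the ends of the deep segments. So its pattern on $X$ is output.
\end{proof}

\subsection{Reduction to vortex instances}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{structure} with $t=c_0k$. Whenever it returns a clique minor, delete a vertex by Proposition~\ref{clique} and repeat. We obtain a tree decomposition whose parameters are $k^{O(1)}$. Add the terminals to all bags and apex sets.

\paragraph{Removing inner cliques.}
We first arrange that no torso has a clique on four inner vertices. In each presentation, take a maximal family of disjoint triangles on inner vertices that together do not separate $\Sigma$. It has at most $\beta(\Sigma)$ members. Move their vertices to the apex set and cut $\Sigma$ along them. Now every triangle on inner vertices separates $\Sigma$.

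Let $H$ be a torso minus its apex set. If $H$ has a proper separation whose separator is a clique of at most three vertices, split the bag accordingly and keep the apex set in both halves. Every old adhesion set lies in one half. The new torsos are induced subgraphs of the old one and inherit its presentation. Repeat this as long as possible, and then move $H$ into the apex set whenever it has at most four vertices.

Suppose that four inner vertices $w,x,y,z$ still form a clique. Then some component $C$ of $H-\{w,x,y,z\}$ is adjacent to all four. An edge from $w$ to $C$ lies, say, in the angle between $wx$ and $wy$ that does not contain $wz$. The triangle $wxy$ separates this edge from $z$. Since the bags of different cuffs are disjoint, $C$ stays on one side of the triangle. So $C$ is not adjacent to $z$, a contradiction.

\paragraph{Dynamic programming.}
Root the decomposition, and assign each edge to the highest bag that contains it. For each node, we compute the folio of the graph $G'$ formed by the edges assigned to its subtree. We take this folio on the adhesion set to the parent, or on the terminals at the root. The answer is read off at the root.

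Fix a node, and let $X$ be the union of that set and the apex set. It suffices to compute $\folio(G',X)$. Delete $X$ from the presentation and then add it to every $B_i$. The graph $G'$ is a union of \emph{pieces} with known folios: the graphs of the children, attached at their adhesion sets, and the edges assigned to this node. The attachments of a piece outside $X$ form a clique in the presented graph. Call a piece \emph{flat} if all of them are inner. In this case there are at most three.

Let $w$ be an inner attachment of a non-flat piece. It has an edge to some boundary vertex $v_i$. Remove from $\Sigma$ a thin neighborhood of this edge, including $w$, and put the edge $y_iw$ into $Y$. The other edges at $w$ now end in consecutive new boundary vertices. We identify these with $w$ and give them the bag $B_i\cup\{w\}$, using an isolated boundary vertex if there are no such edges. Doing this for all such $w$ makes them outer and increases the bag size by at most one.

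A realization has at most $2|X|$ edges incident with $X$. We guess the at most $2|X|$ flat pieces that contain such edges. We make each of their inner attachments $w$ outer by removing a small disk around it, with bags $X\cup\{w\}$ on the new cuff. We then join $X$ to all outer vertices in $Y$. The non-flat pieces and the guessed pieces become parts.

Every other flat piece is replaced by edges. Two of its attachments outside $X$ receive an edge if the piece joins them by a path that avoids its other attachments. These edges are already drawn in $\Sigma$. Those with two outer ends become parts. The others are kept as the inner edges, and all remaining inner edges are deleted. We obtain a $d$-vortex instance with $d=k^{O(1)}$.

For the correct guess, a realization in $G'$ gives one in this instance. Conversely, take a realization in the instance and expand each new edge into a path of its piece. Two edges from one piece share an end outside $X$, so they lie on the same path of the realization. We therefore obtain internally disjoint walks, which can be shortened to paths.

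Hence $\folio(G',X)$ is the union of the folios of $n^{O(|X|)}$ vortex instances of polynomial size. Lemma~\ref{core} gives the claimed running time.
\end{proof}

\section{Discussion}\label{discussion}

\subsection{Running time dependency on $k$ and $n$}

The factor $\log k$ in the exponent arises in one place, the choice of scale in the proof of Theorem~\ref{strip}. There we pass to a polynomially shorter interval $O(\log d)$ times. Every other step is polynomial in $N(d)$. The powers of $\log n$ come from the doubling argument in Lemma~\ref{shallow}, from the guesses, and from the depth of the recursion.

\subsection{Open problems}

\begin{conjecture}
Theorem~\ref{strip} holds with $N(d)=d^{O(1)}$.
\end{conjecture}

With no other change, this would improve Theorem~\ref{main} to $2^{(k\log n)^{O(1)}}$ time, which is quasi-polynomial for polylogarithmically many pairs.

The main question is still whether \textsc{Disjoint Paths} can be solved in $2^{k^{O(1)}}n^{O(1)}$ time. By Theorem~\ref{main}, the weaker bound $2^{k^{O(\log k)}}n^{O(1)}$ would follow from a reduction, within that time, to instances with $2^{k^{O(\log k)}}$ vertices. The treewidth of an instance without irrelevant vertices already satisfies such a bound~\cite{CGKTW}, but we do not know how to reduce the number of vertices.

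\end{document}
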